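\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Leb}{\mathscr L}
\newcommand{\I}{\mathcal I}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\title[The size of the entropy dissipation measure]{On the size of the dissipation measure of entropy solutions to scalar conservation laws}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the entropy dissipation of bounded entropy solutions to
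\[
\partial_tu+\dv_xF(u)=0\quad\mbox{in }(0,T)\times\R^d,
\]
with a smooth genuinely nonlinear flux. For every $d\ge2$ we disprove the conjecture that the dissipation is concentrated on the jump set: a part of it can take place at continuity points of $u$ and have full Hausdorff dimension $d+1$. We also prove that the dissipation is always singular with respect to the Lebesgue measure. The examples show that no generalized Hausdorff measure gives a better statement. The conjecture fails as well under a power-type nonlinearity assumption, for fluxes of any finite smoothness.
\end{abstract}

\maketitle

\section{Introduction}
This paper concerns entropy solutions to the scalar conservation law
\begin{equation}\label{E_CL}
\partial_tu+\dv_xF(u)=0\qquad\mbox{in }\Omega:=(0,T)\times\R^d,
\end{equation}
namely bounded weak solutions such that
\begin{equation}\label{E_ent}
\mu_\eta:=\partial_t\eta(u)+\dv_xQ(u)\le0\qquad\mbox{in }\mathcal D'
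\end{equation}
whenever $\eta$ is convex and $Q'=\eta'F'$ \cite{Kru70}. We normalize them to take values in $[0,1]$. The \emph{dissipation measure} of $u$ is $\nu:=-\mu_{\bar\eta}$, where $\bar\eta(v)=v^2/2$. For every $\eta\in C^2$ with $\eta''>0$, the measure $-\mu_\eta$ lies between two positive multiples of $\nu$.

If $u$ has bounded variation, the chain rule of Vol'pert \cite{Vol67} shows that entropy is dissipated only by shocks. General entropy solutions are not in $BV$, even if the flux is \emph{genuinely nonlinear}:
\begin{equation}\label{E_N}
\Leb^1\big(\{v\in[0,1]:\xi_0+\xi\cdot F'(v)=0\}\big)=0\qquad\mbox{for every }(\xi_0,\xi)\ne0.
\end{equation}
Nevertheless, De Lellis, Otto and Westdickenberg \cite{DLOW03} proved for such fluxes that the \emph{jump set}
\[
J:=\Big\{y\in\Omega:\limsup_{r\to0}r^{-d}\nu(B_r(y))>0\Big\}
\]
is $d$-rectifiable and that $u$ has strong traces on it. The \emph{concentration conjecture} states that
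\begin{equation}\label{E_conj}
\nu(\Omega\setminus J)=0,
\end{equation}
see \cite{DLOW03,DLR03,COW08,Sil19}. It is Property (3') in \cite{Mar22a}.

In one space dimension \eqref{E_conj} is true. It was proved in \cite{DLR03} for fluxes with finitely many inflection points and in \cite{BM17} for general smooth fluxes. It was later extended to solutions whose entropy production is a signed measure, in \cite{Mar22b} for the Burgers equation and in \cite{AMT26} for nondegenerate fluxes.

In several space dimensions the known results towards \eqref{E_conj} are partial, and the question is recorded as open in \cite{AMT26}. Continuous entropy solutions do not dissipate \cite{BBM17,Sil19}. Further results use the power-type form of \eqref{E_N} from \cite{LPT94}: on an interval $V$, it requires that for some $\alpha\in(0,1]$ and $C>0$
\begin{equation}\label{E_P}
\Leb^1\big(\{v\in V:|\xi_0+\xi\cdot F'(v)|\le\e\}\big)\le C\e^\alpha\qquad\mbox{for all }|(\xi_0,\xi)|=1,\ \e>0.
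\end{equation}
For $F\in C^2$ satisfying \eqref{E_P} on $[0,1]$, Silvestre \cite{Sil19} proved that $u$ is continuous outside $J$ and that $\nu(\Omega\setminus\bar J)=0$. The set $J$ can however be dense \cite{GJ19}. Under the same assumption Marconi \cite{Mar22a} proved that the non Lebesgue points form a set of dimension at most $d$, even when $\mu_\eta$ has no sign. He also decomposed the dissipation along characteristics and proposed a Lagrangian form of the conjecture.

Our first result is that \eqref{E_conj} is false for every $d\ge2$, and that the dissipation can be as close to absolutely continuous as one wishes.

\begin{theorem}\label{T_example}
Let $d\ge2$ and let $G:(0,1)\to(0,+\infty)$ satisfy $G(r)\to+\infty$ as $r\to0$. There exist a flux $F\in C^\infty(\R,\R^d)$ satisfying \eqref{E_N}, an entropy solution $u:(0,1)\times\R^d\to[0,1]$ with compactly supported initial datum, and a nonzero measure $0\le\bar\nu\le\nu$ such that:
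\begin{enumerate}
\item $\bar\nu$ is concentrated on the continuity points of $u$, and in particular $\nu(\Omega\setminus J)>0$;
\item there is $\bar r>0$ such that $\bar\nu(B_r(y))\le G(r)\,r^{d+1}$ for every $y$ and every $r<\bar r$.
\end{enumerate}
If $G(r)=r^{-s}$ with $s>0$, then for every integer $m\ge2$ the same holds with a flux $F\in C^m(\R,\R^d)$ satisfying \eqref{E_P} on $[0,1]$.
\end{theorem}

For $G(r)=|\log r|$ the measure $\bar\nu$ vanishes on every set of Hausdorff dimension less than $d+1$. The last sentence of the theorem shows that the conjecture also fails under the assumptions of \cite{Sil19,Mar22a}, with dimension arbitrarily close to $d+1$. Our second result says that Theorem \ref{T_example} is sharp.

\begin{theorem}\label{T_singular}
Assume that $F\in C^{d+1}$ satisfies \eqref{E_N}, or that $F\in C^2$ satisfies \eqref{E_P} on $[0,1]$. Then every entropy solution $u:\Omega\to[0,1]$ is continuous at each of its Lebesgue points, and $\nu\perp\Leb^{d+1}$.
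\end{theorem}

For smooth genuinely nonlinear fluxes and $d\ge 2$, the two theorems determine the size of the set where entropy is dissipated: it is Lebesgue negligible, and no better bound holds in this class. We do not decide \eqref{E_conj} for fluxes which are $C^\infty$ and at the same time satisfy \eqref{E_P}; see Remark \ref{R_type}.

The example is obtained by repeatedly splitting shocks. As observed by Serre \cite{Ser21}, a shock between two constant states can be bent as long as its normal stays in the cone of admissible directions. We choose the flux so that, after bending, almost all the dissipation takes place on a flat piece where the entropy condition is an equality at many intermediate values. There we split the shock into many weak parallel shocks. This violates the Rankine--Hugoniot condition by a small amount, which we compensate with a Lipschitz wave stored in the initial datum. Each weak shock is of the same type as the original one, so the step can be iterated, with a summable loss of dissipation. The step is invariant under linear changes of variables. Hence the fraction of volume that it discards does not depend on the length scales, and this gives (2).

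Theorem \ref{T_singular} follows from a lower bound for the commutator in the uniqueness proof of Perthame \cite{Per98}, together with a version of the De Giorgi iteration of \cite{Sil19} localized in the kinetic variable.

\textbf{Structure of the paper.} Section \ref{S_prel} contains the kinetic formulation and some facts on stationary shocks. Theorem \ref{T_singular} is proved in Section \ref{S_singular}. The flux of Theorem \ref{T_example} is built in Section \ref{S_flux} and the solution in Section \ref{S_solution}.

\section{Preliminaries and setting}\label{S_prel}
\subsection{Kinetic formulation}
We write $y=(t,x)$, $f(v)=(v,F(v))$ and $\chi(y,v)=\mathbf 1_{\{v<u(y)\}}$. By \eqref{E_ent} with $\eta=(\cdot-v)^+$,
\begin{equation}\label{E_muv}
\mu^v:=-\dv_y\int_v^{+\infty}f'(w)\chi(\cdot,w)\,dw
\end{equation}
is a nonnegative measure, and it vanishes for $v\notin(0,1)$. The measure $\mu:=\mu^v\,dv$ on $\Omega\times\R$ has marginal $\nu$ on $\Omega$ and satisfies the kinetic equation of \cite{LPT94}:
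\[
f'(v)\cdot\nabla_y\chi=\partial_v\mu.
\]
For $0\le\varphi\in C^1_c(\Omega)$, formula \eqref{E_muv} gives
\begin{equation}\label{E_cacc}
\int\varphi\,d\mu^v\le C\|\nabla\varphi\|_\infty\,\Leb^{d+1}(\{u>v\}\cap\supp\varphi).
\end{equation}

We call $y$ a \emph{continuity point} if the essential oscillation of $u$ on $B_r(y)$ tends to $0$ with $r$. We denote by $\mathcal R$ the set of such points and we define $u$ on $\mathcal R$ as its essential limit. Testing the entropy $(\cdot-u(y))^2/2$ with a cutoff function shows that $\mathcal R\cap J=\emptyset$. Since $\mu^v$ vanishes on open sets where $u>v$ a.e.\ or $u<v$ a.e., we have
\begin{equation}\label{E_graph}
\mu\llcorner(\mathcal R\times\R)=(\mathrm{id},u)_\sharp(\nu\llcorner\mathcal R).
\end{equation}

\subsection{Stationary shocks in the plane}
Consider the equation
\begin{equation}\label{E_AB}
\partial_tu+\partial_XA(u)+\partial_YB(u)=0,
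\end{equation}
and set $\Pi_\beta:=A+\beta B$ for $\beta\in\R$. Let $u$ be a Lipschitz solution in each of the regions cut out by finitely many time independent Lipschitz graphs $X=g(Y)$. Assume that its traces $u^l$ from $\{X<g\}$ and $u^r$ from $\{X>g\}$ satisfy $u^l<u^r$. By the chain rule, $u$ is an entropy solution if and only if almost everywhere on each graph
\begin{equation}\label{E_adm}
\Pi_\beta(u^l)=\Pi_\beta(u^r)=\min_{[u^l,u^r]}\Pi_\beta,\qquad\mbox{where }\beta=-g'(Y).
\end{equation}
Such a jump is called \emph{admissible}. Its contribution to $\nu$ is
\begin{equation}\label{E_density}
\Big(\int_{u^l}^{u^r}\big(\Pi_\beta(v)-\Pi_\beta(u^l)\big)dv\Big)\,dt\,dY.
\end{equation}

The next lemma provides Lipschitz solutions with a prescribed stationary trace on a graph, which are constant away from the graph.

\begin{lemma}\label{L_ext}
There is a universal constant $c_0>0$ with the following property. Let $V$ be an interval, $\bar v\in V$, and let $A,B\in C^2(V)$ satisfy $B'=RA'$ with $|R|\le2$. Let $a>0$ and let $g:\R\to\R$, $w:\R\to V$ be Lipschitz functions with
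\begin{equation}\label{E_small}
\Lip g+a\Lip(R\circ w)+\frac{\|(A',B')\|_\infty}{a}+\|(A'',B'')\|_\infty\Big(\Lip w+\frac{\|w-\bar v\|_\infty}{a}\Big)\le c_0.
\end{equation}
Then \eqref{E_AB} has a Lipschitz solution $U:[0,1]\times\R^2\to V$ such that
\begin{enumerate}
\item $U\big(t,g(Y)+\tau,Y+\tau R(w(Y))\big)=w(Y)$ for $|\tau|\le a/4$;
\item $U(t,X,Y)=\bar v$ if $|X-g(Y)|\ge2a$, or if $w=\bar v$ on $[Y-3a,Y+3a]$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\bar\tau$ be the truncation of $\tau$ to $[-a,a]$ and set
\[
\Phi(\tau,Y):=\big(g(Y)+\tau,\ Y+\bar\tau R(w(Y))\big).
\]
If $g=0$ this map is triangular, and it is a bi-Lipschitz homeomorphism of $\R^2$ with universal constants. The same is then true when $\Lip g$ is small. Let $\vartheta:\R\to[0,1]$ be $2$-Lipschitz, equal to $1$ on $[-\frac12,\frac12]$ and to $0$ outside $[-1,1]$, and define $U_0$ by
\[
U_0(\Phi(\tau,Y)):=\bar v+\vartheta(\tau/a)\,(w(Y)-\bar v).
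\]
By \eqref{E_small} the vector field $\mathbf b:=(A',B')\circ U_0$ satisfies $\Lip\mathbf b\le\frac12$ and $|\mathbf b|\le c_0a$. Therefore $U(t,P+t\mathbf b(P)):=U_0(P)$ defines a Lipschitz solution for $t\in[0,1]$, and (2) holds. If $|\tau|\le a/4$, the characteristic issuing from $\Phi(\tau-tA'(w(Y)),Y)$ carries the value $w(Y)$ and reaches $\Phi(\tau,Y)$ at time $t$. This is (1).
\end{proof}

\section{Singularity of the dissipation measure}\label{S_singular}
The first proposition needs no nonlinearity assumption.

\begin{proposition}\label{P_sing}
Let $F\in C^1$ and let $u$ be an entropy solution. Then $\nu\llcorner\mathcal R\perp\Leb^{d+1}$.
\end{proposition}
\begin{proof}
Let $\omega_\e\ge0$ be a standard mollifier in $y$, and set $\chi_\e:=\omega_\e*\chi$ and $\mu_\e(\cdot,v):=\omega_\e*\mu^v\ge0$. By \eqref{E_muv}, $\mu_\e$ is Lipschitz in $v$, it vanishes for $v=0,1$, and $\partial_v\mu_\e=f'\cdot\nabla_y\chi_\e$. As in \cite{Per98}, we compute
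\[
\frac12\dv_y\int_0^1f'(v)(\chi_\e^2-\chi_\e)\,dv=\int_0^1\chi_\e\,\partial_v\mu_\e\,dv
=\int\omega_\e(y-y')\,\mu_\e(y,u(y'))\,dy'=:\mathcal E_\e(y).
\]
Since $\chi_\e^2-\chi_\e\to0$ in $L^1_{\rm loc}$ and $\mathcal E_\e\ge0$, it follows that $\mathcal E_\e\to0$ in $L^1_{\rm loc}(\Omega)$.

Let $g:\Omega\to[0,1]$ satisfy $g\Leb^{d+1}\le\nu\llcorner\mathcal R$. We have to show that $g=0$. For fixed $y$, the measure $\mu_\e(y,v)\,dv$ is the $v$-marginal of $\omega_\e(y-\cdot)\mu$. By \eqref{E_graph} it is larger than $u_\sharp\big(\omega_\e(y-\cdot)g\Leb^{d+1}\big)$. The latter measure has therefore a density $\pi\le\mu_\e(y,\cdot)$, and
\[
\mathcal E_\e(y)\ge\int_0^1\mu_\e(y,v)\pi(v)\,dv\ge\int_0^1\pi^2\,dv\ge\Big(\int_0^1\pi\,dv\Big)^2=(\omega_\e*g)^2(y).
\]
Letting $\e\to0$ we get $g=0$ almost everywhere.
\end{proof}

It remains to prove that almost every point belongs to $\mathcal R$. We use the following form of the averaging lemma of \cite{LPT94}. We include a short proof, based on a comparison with the free transport as in \cite[Section 3]{Mar22a}.

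\begin{lemma}\label{L_avg}
Let $F\in C^2$ satisfy \eqref{E_P} on a compact interval $V$. Let $g:\R^{d+1}\times\R\to[0,1]$ and the measures $\mu_0,\mu_1$ have compact support in $\R^{d+1}\times V$, and assume that
\[
f'\cdot\nabla_yg=\mu_0+\partial_v\mu_1,\qquad\|g\|_{L^1}+\|\mu_0\|+\|\mu_1\|\le M.
\]
Then, with $\alpha':=\frac{\alpha}{4(d+1)}$, for every $b\in(0,1)$ it holds
\[
\Leb^{d+1}\Big(\Big\{\int g\,dv\ge b\Big\}\Big)\le Cb^{-3}M^{1+\alpha'}.
\]
\end{lemma}
\begin{proof}
By Chebyshev's inequality we can assume that $M/b$ is small. Let $g=g_{\le j_0}+\sum_{j>j_0}g_j$ be a Littlewood--Paley decomposition in $y$. Since $|\int g_{\le j_0}dv|\le C2^{(d+1)j_0}M$, we can choose $j_0\ge0$ so that this term is at most $b/3$ and $2^{(d+1)j_0}$ is comparable with $b/M$. For $j>j_0$ let $\tau_j:=2^{-3j/4}$ and write $g_j=g_j^1+g_j^2$, where
\begin{align*}
g_j^1(y,v)&:=\frac1{\tau_j}\int_0^{\tau_j}g_j(y-\tau f'(v),v)\,d\tau,\\
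g_j^2(y,v)&:=\int_0^{\tau_j}\Big(1-\frac\tau{\tau_j}\Big)(f'\cdot\nabla_yg_j)(y-\tau f'(v),v)\,d\tau.
\end{align*}
The map $g_j\mapsto g_j^1$ has a Fourier multiplier bounded by $\min\{1,2/|\tau_jf'(v)\cdot\Xi|\}$ at the frequency $\Xi$. By \eqref{E_P} and the Cauchy--Schwarz inequality,
\[
\Big\|\int g_j^1\,dv\Big\|_{L^2}\le C(2^j\tau_j)^{-\alpha/2}\|g\|_{L^2}\le C2^{-\alpha j/8}M^{1/2}.
\]
Using the equation and integrating by parts in $v$, we get
\[
\Big\|\int g_j^2\,dv\Big\|_{L^1}\le C(\tau_j+2^j\tau_j^2)M\le C2^{-j/2}M.
\]
We sum over $j>j_0$ and apply Chebyshev's inequality to both sums. The measure in the statement is then at most $Cb^{-2}2^{-\alpha j_0/4}M$, which gives the claim.
\end{proof}

\begin{proposition}\label{P_cont}
Let $F\in C^2$ and assume that every nontrivial subinterval of $[0,1]$ contains a nontrivial interval on which \eqref{E_P} holds. Then every Lebesgue point of an entropy solution belongs to $\mathcal R$.
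\end{proposition}
\begin{proof}
Let $\bar y$ be a Lebesgue point with value $\bar u$. By symmetry it is enough to prove that the essential upper limit of $u$ at $\bar y$ is at most $\bar u$, and we can assume that $\bar u<1$. Given $\e>0$, let $V=[v_0,v_0+l]\subset(\bar u,\bar u+\e)\cap[0,1]$ satisfy \eqref{E_P}. We replace $u$ by $u(\bar y+r\,\cdot)$ with $r$ small and we set
\[
v_k:=v_0+l(1-2^{-k}),\qquad B^k:=B_{\frac12+2^{-k-1}}(0),\qquad M_k:=\Leb^{d+1}(\{u>v_k\}\cap B^k).
\]
Notice that $M_0\to0$ as $r\to0$.

Let $\varphi\in C^1_c(B^k)$ and $\psi\in C^1_c((v_k,v_{k+1}))$ take values in $[0,1]$, with $\varphi=1$ on $B^{k+1}$, $\int\psi\ge c2^{-k}$ and $|\nabla\varphi|+|\psi'|\le C2^k$. The function $g:=\varphi\psi\chi$ solves
\[
f'\cdot\nabla_yg=\psi\chi\,f'\cdot\nabla\varphi-\varphi\psi'\mu+\partial_v(\varphi\psi\mu).
\]
By \eqref{E_cacc}, Lemma \ref{L_avg} applies with $M=C4^kM_k$. Since $\int g\,dv\ge c2^{-k}$ on $\{u>v_{k+1}\}\cap B^{k+1}$, we obtain $M_{k+1}\le C^{k+1}M_k^{1+\alpha'}$, with $C$ independent of $k$ and $r$. If $M_0$ is small this forces $M_k\to0$, so that $u\le\bar u+\e$ a.e.\ in $B_{1/2}(0)$.
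\end{proof}

\begin{proof}[Proof of Theorem \ref{T_singular}]
By Propositions \ref{P_sing} and \ref{P_cont}, we only need to check the assumption of Proposition \ref{P_cont} when $F\in C^{d+1}$ satisfies \eqref{E_N}. If the Wronskian $\det(F'',\dots,F^{(d+1)})$ vanished on an interval, the components of $F''$ would be linearly dependent on a subinterval, against \eqref{E_N}. So it is nonzero on a dense open subset of $[0,1]$. On every compact interval in this set the vectors $f',\dots,f^{(d+1)}$ span $\R^{d+1}$, and \eqref{E_P} holds with $\alpha=1/d$ by the usual sublevel set estimate \cite[Section 2.3]{Sil19}.
\end{proof}

\section{Construction of the flux}\label{S_flux}
We build a flux $F:\R\to\R^2$ of class $C^m$, where $m=\infty$ for the first part of Theorem \ref{T_example} and $2\le m<\infty$ for the second one. The other $d-2$ components are added in Proposition \ref{P_nonlinear}.

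\subsection{Profiles and parameters}
Let $\phi(z):=0$ for $|z|\ge1$, and for $|z|<1$ let
\[
\phi(z):=(1-z^2)^{m+1}\quad\mbox{if }m<\infty,\qquad\phi(z):=\exp\Big(-\frac{z^2}{1-z^2}\Big)\quad\mbox{if }m=\infty.
\]
Then $\phi$ is even, $\phi(0)=1$, $\phi''(0)<0$, and $\phi'<0$ on $(0,1)$. Let $\zeta$ be the multiple of $\int_{-\infty}^z\phi(4z'-3)\,dz'$ which equals $1$ for $z\ge1$. It vanishes for $z\le\frac12$.

Unless otherwise stated, the constants $c,C>0$ depend only on $\phi$. We fix $\lambda_0>0$ with $1/\lambda_0\in\mathbb N$, small in terms of these constants, and we set
\begin{equation}\label{E_par}
\lambda_{k+1}:=\lambda_k^{100},\quad N_k:=\lambda_k^{-1},\quad\gamma_k:=\lambda_k^2,\quad r_k:=\lambda_k^4,\quad\delta_k:=\lambda_k^8.
\end{equation}
Then we set $\theta_{-1}:=1$ and we choose amplitudes $\theta_k>0$, $k\ge 0$, such that
\begin{equation}\label{E_theta}
\theta_k\le\lambda_k^4\theta_{k-1}\qquad\mbox{and}\qquad G\ge r_{k+2}^{-1}\ \mbox{ on }(0,\theta_k).
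\end{equation}
If $m=\infty$ we also require $\theta_k\le\lambda_k^k$. If $m<\infty$ and $G(r)=r^{-s}$, we take
\begin{equation}\label{E_M}
\theta_k:=\lambda_k^M,\qquad M:=\max\{4\cdot10^4/s,\ 8(2m+5+d)\}.
\end{equation}

Starting from $p_0:=(1,0)$ and $q_0:=(0,\theta_0)$, we define vectors of $\R^2$ by
\begin{equation}\label{E_vec}
e_k:=p_k-q_k,\qquad p_{k+1}:=\phi(\delta_{k+1})\,q_k,\qquad q_{k+1}:=\rho_ke_k,
\end{equation}
where $\rho_k>0$ is such that $|q_{k+1}|=\theta_{k+1}$. We have $\theta_{k-1}/2\le|p_k|\le\theta_{k-1}$ and $\rho_k\le\lambda_{k+1}^4$. The angle between the lines $\R p_k$ and $\R q_k$ changes by at most $C\lambda_k^4$ when $k$ increases by one, so it is always at least $\pi/3$. In particular
\begin{equation}\label{E_trans}
\frac{|\xi\cdot q_k|}{\theta_k}+\frac{|\xi\cdot q_{k+1}|}{\theta_{k+1}}\ge c|\xi|\qquad\mbox{for every }\xi\in\R^2,
\end{equation}
and the coordinates of a unit vector in the basis $(p_k,e_k)$ are bounded by $C/\theta_k$.

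\subsection{Definition of the flux}
We define families $\I_k$ of closed intervals of equal length $\ell_k$, called \emph{cells of generation $k$}, starting from $\I_0:=\{[0,1]\}$. Each $I\in\I_k$ is divided into consecutive intervals
\[
S_0,\ I_1,\ S_1,\ \dots,\ I_{N_k},\ S_{N_k}.
\]
The \emph{spikes} $S_i=[v_i-\gamma_k,v_i+\gamma_k]$ have length $2\gamma_k$, and we say that they have generation $k$. The \emph{children} $I_i$ have equal length $\ell_{k+1}$, and all the children form $\I_{k+1}$. By induction $\ell_k\ge\lambda_k^{1/2}$ and
\begin{equation}\label{E_ell}
(1-4\lambda_k^{1/2})\ell_k\le N_k\ell_{k+1}\le\ell_k,\qquad\gamma_k\le\ell_{k+1}\le\lambda_k.
\end{equation}
We denote by $\mathcal C_k$ the union of the cells of generation $k$. To the child $I_i$ we attach an interval and two \emph{end states}:
\[
\hat I_i:=[v_{i-1},v_i],\qquad v_{I_i}^-:=v_{i-1}+\gamma_k\delta_{k+1},\qquad v_{I_i}^+:=v_i-\gamma_k\delta_{k+1}.
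\]

Let $z_i:=(v-v_i)/\gamma_k$ and $b_i:=(1+i\lambda_k)\gamma_{k+1}$. Let $L_i$ be the affine function of $v$ with
\[
L_i(v^-_{I_i})=b_{i-1}\delta_{k+1}^3\phi(\delta_{k+1}),\qquad L_i(v^+_{I_i})=-b_i\delta_{k+1}^3\phi(\delta_{k+1}),
\]
and let $\kappa_i$ be its slope. The difference $v^+_{I_i}-v^-_{I_i}\in[\gamma_k,1]$ does not depend on $i$. Hence $|\kappa_i|\le 1$ and
\begin{equation}\label{E_L}
|L_i|+\gamma_k|\kappa_i|\le C\gamma_{k+1}\delta_{k+1}^3\ \mbox{ on }\hat I_i,\qquad|\kappa_i-\kappa_{i'}|\ge\lambda_{k+1}^{27}\ \mbox{ for }i\ne i'.
\end{equation}
We set
\begin{equation}\label{E_FI}
F_I(v):=-q_k\sum_{i=0}^{N_k}\phi(z_i)+q_{k+1}\Big(\sum_{i=0}^{N_k}b_iz_i^3\phi(z_i)+\sum_{i=1}^{N_k}\zeta(z_{i-1})\zeta(-z_i)L_i(v)\Big)
\end{equation}
and
\[
F_k:=\sum_{I\in\I_k}F_I,\qquad F:=\sum_{k\ge0}F_k.
\]
The first term in \eqref{E_FI} allows shocks to split. The second one is much smaller and makes $F$ genuinely nonlinear.

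Each $F_I$ is of class $C^m$ and is supported in $I$. For every finite $j\le m$ we have $\|F_k\|_{C^j}\le C_j\theta_k\gamma_k^{-j}$, so that $F\in C^m$. On $I\in\I_k$ the function $\sum_{j<k}F_j$ is affine, and we denote its slope by $\sigma_I$. Then
\begin{equation}\label{E_sigma}
\sigma_{I_i}=\sigma_I+\kappa_iq_{k+1},\qquad|F'-\sigma_I|\le C\theta_k/\gamma_k\ \mbox{ on }I.
\end{equation}

Given $I\in\I_k$ with $k\ge1$, we define $A,B:\hat I\to\R$ by
\begin{equation}\label{E_frame}
F(v)-F(v_I^-)-(v-v_I^-)\sigma_I=A(v)p_k+B(v)e_k,
\end{equation}
and again $\Pi_\beta:=A+\beta B$. The next lemma collects the properties of $A$ and $B$ needed in Section \ref{S_solution}.

\begin{lemma}\label{L_shape}
Let $I\in\I_k$ with $k\ge1$.
\begin{enumerate}
\item Parametrize either component of $\hat I\setminus I$ by $z=\dist(v,\partial\hat I)/\gamma_{k-1}$. Then $A=B=0$ at the end state $z=\delta_k$, and for $|\beta|\le N_k$
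\[
cz\le\partial_z\Pi_\beta\le Cz\ \mbox{ on }[\delta_k/2,1/2],\qquad\Pi_\beta\ge c\ \mbox{ on }[1/2,1].
\]
On $[\delta_k/2,2\delta_k]$ the function $R:=B'/A'$ satisfies $|R|\le1$, and $|\partial_zR|+|\partial_z^2A|+|\partial_z^2B|\le C$.
\item On the spike $S_i\subset I$ it holds $A=1-\phi(z_i)$, and $B=(1+\rho_kb_iz_i^3)\phi(z_i)$ if $|z_i|\le\frac12$. In particular $\Pi_\beta(v_i)=\beta$. On the children of $I$ it holds $A\ge\frac12$.
\item On $I$ it holds
\[
\Pi_\beta\ge0\ \mbox{ if }0\le\beta\le N_k,\qquad\Pi_\beta\ge\beta\ \mbox{ if }|\beta|\le\tfrac12,\qquad\Pi_1\ge1-\lambda_{k+1}.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
On $\hat I\setminus I$ the functions $F_j$ with $j\ge k$ vanish. We apply \eqref{E_FI} to the parent of $I$, and we denote by $L$ the affine function attached to $I$. The left hand side of \eqref{E_frame} equals
\begin{equation}\label{E_ramp}
\big(\phi(\delta_k)-\phi(z)\big)q_{k-1}+\big(\pm bz^3\phi(z)+(\zeta(z)-1)L\big)q_k,
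\end{equation}
with $0<b\le2\gamma_k$. By the choice of $L$ this vanishes at $z=\delta_k$. Since $q_{k-1}=p_k/\phi(\delta_k)$ and $q_k=p_k-e_k$, the coefficient of $q_k$ in \eqref{E_ramp} is $-B$, and $\Pi_1=1-\phi(z)/\phi(\delta_k)$. By \eqref{E_L},
\[
|\partial_zB|\le C\gamma_kz^2\ \mbox{ on }[\delta_k/2,1],\qquad|\partial_z^2B|\le C\gamma_kz\ \mbox{ on }[0,1/2].
\]
Now (1) follows from $\Pi_\beta=\Pi_1+(\beta-1)B$, from $N_k\gamma_k=\lambda_k$, and from $cz\le-\phi'(z)\le Cz$ on $[0,\frac12]$.

At $z=1$ the vector \eqref{E_ramp} equals $p_k$. Hence on $I$ the left hand side of \eqref{E_frame} is $p_k+F_I+\sum_{j>k}F_j$. On the spike $S_i$ the last sum vanishes, and \eqref{E_FI} gives
\[
A=1-\phi(z_i),\qquad B=\phi(z_i)+E,\qquad|E|\le C\rho_k|z_i|^3\le\lambda_{k+1}A,
\]
with $E=\rho_kb_iz_i^3\phi(z_i)$ for $|z_i|\le\frac12$. Thus $\Pi_\beta-\beta=(1-\beta)A+\beta E$, and $\Pi_\beta\ge A-\beta|E|$ for $\beta\ge0$. This proves (2) and (3) on the spikes. On the children they follow from
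\[
|A-1|+|B|\le C\theta_{k+1}/\theta_k\le\lambda_{k+1}.\qedhere
\]
\end{proof}

\subsection{Nonlinearity}
Let $n:=2m+5$ if $m<\infty$ and $n:=0$ if $m=\infty$.

\begin{proposition}\label{P_nonlinear}
The flux $\tilde F(v):=(F(v),v^{n+3},\dots,v^{n+d})\in\R^d$, which equals $F$ when $d=2$, satisfies \eqref{E_N}. If $m<\infty$ it satisfies \eqref{E_P} on $[0,1]$.
\end{proposition}
\begin{proof}
Since $\tilde F'$ is bounded on $[0,1]$, it is enough to consider $|\xi|=1$, arbitrary $\xi_0\in\R$ and small $\e$. For a unit vector $\xi\in\R^2$ let
\[
Z_\e:=\{v\in[0,1]:|\xi_0+\xi\cdot F'(v)|\le\e\}.
\]
We will use a standard consequence of the Remez inequality: if a polynomial $P$ of degree at most $D$ has a coefficient of modulus at least $\Lambda$, then
\begin{equation}\label{E_remez}
\Leb^1(\{z\in[-1,1]:|P(z)|\le\e\})\le C_D(\e/\Lambda)^{1/D}.
\end{equation}

Step 1. We claim that for every $k\ge1$ and $0\le\e\le\theta_{k+2}$
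\begin{equation}\label{E_cells}
\Leb^1(Z_\e\cap\mathcal C_{k+2})\le\lambda_{k-1}.
\end{equation}
By \eqref{E_trans} there is $j\in\{k,k+1\}$ with $|\xi\cdot q_j|\ge c\theta_j$. Notice that $\e\le\lambda_{j+1}\theta_j$. If $I\in\I_j$, then \eqref{E_sigma} gives
\[
|F'-\sigma_I|\le C\theta_{j+1}/\gamma_{j+1}\le\lambda_{j+1}\theta_j\qquad\mbox{on }I\cap\mathcal C_{j+1}.
\]
On the other hand, if $I\ne I'$ in $\I_j$ have the same parent, then $|\xi\cdot(\sigma_I-\sigma_{I'})|\ge c\lambda_j^{27}\theta_j$ by \eqref{E_L}. Therefore $Z_\e\cap\mathcal C_{j+1}$ meets at most one of the $N_{j-1}$ children of each cell in $\I_{j-1}$, and \eqref{E_cells} follows.

Step 2. Let $m<\infty$ and $d=2$. We cut each spike of generation $j$ into four \emph{pieces} at $z_i=0,\pm\frac12$. On each piece $\xi_0v+\xi\cdot F(v)$ is a polynomial in $z_i$ of degree at most $n$. The coefficient of $z_i^{2m+5}$ is $\pm b_i\,\xi\cdot q_{j+1}$, and that of $z_i^{2m+2}$ is $\pm\xi\cdot q_j+O(|\xi\cdot q_{j+1}|)$. By \eqref{E_trans} one of the two has modulus at least $c\gamma_{j+1}\theta_{j+1}\ge c\theta_{j+1}^2$. Hence the same lower bound holds for a coefficient of $\xi_0+\xi\cdot F'$, seen as a polynomial in $z_i$.

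Let $k$ be the largest integer with $\e\le\theta_{k+2}^4$. The complement of $\mathcal C_{k+2}$ is covered by the spikes of generation at most $k+1$, whose total length is at most $1$. By \eqref{E_remez} and \eqref{E_cells},
\[
\Leb^1(Z_\e)\le C(\e/\theta_{k+2}^2)^{1/n}+\lambda_{k-1}\le C\e^{1/(2n)}+\lambda_{k-1}.
\]
By \eqref{E_M}, $\e>\theta_{k+3}^4$ is larger than a fixed power of $\lambda_{k-1}$. This proves \eqref{E_P}.

Step 3. Let $m<\infty$ and $d\ge3$; in this step the constants depend also on $d$. We write $\xi=(\xi',\xi'')\in\R^2\times\R^{d-2}$. Let $k$ be the largest integer with $\e\le\theta_k^{1/2}$, so that $\theta_k\le\e^{1/50}$. If $|\xi''|\le\theta_k^{1/4}$, the set in \eqref{E_P} is contained in $\{|\xi_0+\xi'\cdot F'|\le C\theta_k^{1/4}\}$, and we conclude by Step 2.

Assume that $|\xi''|>\theta_k^{1/4}$. The cells of generation $k$ and the pieces of the earlier spikes cover $[0,1]$, and there are at most $2/\gamma_{k-1}\le\lambda_k^{-1}$ of them. On each of these intervals $F'$ is within $\theta_k^{1/2}$ of a polynomial of degree less than $n$, by \eqref{E_sigma}. So $\xi_0+\xi\cdot\tilde F'$ is within $\theta_k^{1/2}$ of a polynomial in $v$ of degree at most $n+d$ with a coefficient of modulus at least $c\theta_k^{1/4}$. By \eqref{E_remez} and \eqref{E_M}, the set in \eqref{E_P} has measure at most
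\[
C\lambda_k^{-1}\theta_k^{\frac1{4(n+d)}}\le C\theta_k^{\frac1{8(n+d)}}\le C\e^{\frac1{400(n+d)}}.
\]

Step 4. Let $m=\infty$ and $\xi=(\xi',\xi'')\ne0$. Suppose that $Z:=\{\xi_0+\xi\cdot\tilde F'=0\}$ has positive measure in $\mathcal C:=\bigcap_k\mathcal C_k$. At a density point of $Z\cap\mathcal C$, all derivatives of order at least two of both $\xi\cdot\tilde F$ and $F$ vanish. Hence $\xi''=0$, and we contradict \eqref{E_cells} with $\e=0$ and $k\to\infty$.

Suppose instead that $Z$ has positive measure in a piece of a spike of generation $j$. By analyticity, on this piece
\[
\big(-\xi'\cdot q_j+b_iz_i^3\,\xi'\cdot q_{j+1}\big)\phi(z_i)+(\xi'\cdot q_{j+1})\,\zeta(|z_i|)L
\]
is a polynomial, where $L$ is affine or zero. On the two inner pieces the second term vanishes. On an outer piece it is flat at $|z_i|=\frac12$ and it agrees with a function analytic on $(-1,1)$, so it vanishes there as well. Hence the first term is a polynomial on $(-1,1)$. Being flat at $z_i=1$, it is zero, and $\xi'=0$ by \eqref{E_trans}. Then $\xi_0+\xi\cdot\tilde F'$ is a nonzero polynomial, which is a contradiction.
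\end{proof}

\section{Construction of the solution}\label{S_solution}
In this section $d=2$, except at the end of the proof of Theorem \ref{T_example}. Given $I\in\I_k$ with $k\ge1$ and $x_0\in\R^2$, we introduce the moving coordinates
\[
x=x_0+t\sigma_I+Xp_k+Ye_k.
\]
For solutions with values in $\hat I$ they turn \eqref{E_CL} into \eqref{E_AB}, with $A$ and $B$ given by \eqref{E_frame}.

\begin{definition}
A \emph{window} of the cell $I\in\I_k$ is a set of the form
\[
W=\{0\le t\le1,\ |Y|\le r_k,\ |X+Y|\le2r_k\}.
\]
Its time slices are the parallelograms $x_0+t\sigma_I+[-2r_k,2r_k]p_k+[-r_k,r_k]q_k$. The \emph{flat shock} in $W$ is the function equal to $v_I^-$ for $X+Y<0$ and to $v_I^+$ for $X+Y>0$. The \emph{weight} of $W$ is
\[
D_k:=2r_k\ell_k|\det(p_k,q_k)|.
\]
\end{definition}

The flat shock is admissible by Lemma \ref{L_shape} with $\beta=1$. By \eqref{E_density} and Lemma \ref{L_shape}(3), its dissipation in $W$ per unit time, measured in the original coordinates, is at least
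\begin{equation}\label{E_flat}
(1-\lambda_{k+1})D_k.
\end{equation}

\subsection{Splitting of a shock}
The following proposition is the inductive step.

\begin{proposition}\label{P_split}
Let $W$ be a window of $I\in\I_k$. There exist a piecewise Lipschitz entropy solution $\tilde u:W\to\hat I$ and pairwise disjoint windows $W_1,\dots,W_P\subset W$ of children of $I$ such that:
\begin{enumerate}
\item in a neighborhood of the lateral boundary of $W$, which does not meet any $W_i$, the function $\tilde u$ is the flat shock of $W$;
\item in each $W_i$ the function $\tilde u$ is the flat shock of $W_i$;
\item $(1-C\lambda_k^{1/2})D_k\le PD_{k+1}\le D_k$.
\end{enumerate}
\end{proposition}
\begin{proof}
We drop the index $k$, we mark the parameters of generation $k+1$ with a prime, and we write $v^\pm=v_I^\pm$. Recall that $N=\lambda^{-1}$, $r=\lambda^4$ and $\delta=\lambda^8$. We set
\[
h:=\lambda^{40},\qquad Y_i:=(1-i\lambda)r\quad\mbox{for }i=1,\dots,8.
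\]

Step 1. We bend the shock. Let $g$ be continuous, with $g(Y)=0$ for $|Y|\le Y_2$, $g(Y)=-Y$ for $|Y|\ge Y_1$, and affine on the two remaining intervals. Then $|g(Y)+Y|\le r$ and $0\le-g'\le N$. By Lemma \ref{L_shape}(1) and (3), the jump from $v^-$ to $v^+$ across $X=g(Y)$ is admissible.

Step 2. We split the central part. Let $\varphi:\R\to[0,1]$ be smooth, equal to $1$ for $|Y|\le Y_4$ and positive exactly for $|Y|<Y_3$, with $|\varphi'|\le C\lambda^{-5}$ and $|\varphi''|\le C\lambda^{-10}$. For $j=0,\dots,N+1$ let
\[
g_j:=g+jh\varphi,\qquad\beta_j:=-jh\varphi',\qquad\mbox{so that}\qquad|\beta_j|\le C\lambda^{34},\quad|\beta_j'|\le C\lambda^{29}.
\]
We are going to put the constant $v_j$, the center of the spike $S_j$, between the graphs of $g_j$ and $g_{j+1}$. Across the last graph the Rankine--Hugoniot condition then requires an outer state $w(Y)$ with
\begin{equation}\label{E_RH}
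\Pi_\beta(w)=\Pi_\beta(v_N)=\beta,\qquad\mbox{where }\beta=\beta_{N+1}(Y).
\end{equation}

Let $V$ be the part of the right component of $\hat I\setminus I$ where $z\in[\delta/2,2\delta]$. On $V$ the derivative $\partial_z\Pi_\beta$ is comparable with $\delta$, and $\Pi_\beta$ vanishes at $z=\delta$. Since $|\beta|$ is much smaller than $\delta^2$, equation \eqref{E_RH} has exactly one solution $w(Y)\in V$. By the implicit function theorem the corresponding $z(Y)$ satisfies
\[
|z-\delta|\le C|\beta|/\delta\le C\lambda^{26},\qquad|z'|\le C|\beta'|/\delta\le C\lambda^{21}.
\]
Moreover $w=v^+$ for $|Y|\ge Y_3$.

We apply Lemma \ref{L_ext} to $w$ and to the graph of $(N+1)h\varphi$, with $\bar v=v^+$ and $a=\lambda^6$. By Lemma \ref{L_shape}(1) and $\lambda\le\gamma_{k-1}\le1$, the four terms in \eqref{E_small} are at most $C\lambda^{34}$, $C\lambda^{27}$, $C\lambda$ and $C\lambda^{18}$. We obtain a Lipschitz solution $U$, which equals $v^+$ outside $\{|X|\le3a,\ |Y|\le Y_2\}$ and has trace $w$ on the graph of $g_{N+1}$. Define
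\[
u^*:=\begin{cases}
v^-&\mbox{if }X<g_0(Y),\\
v_j&\mbox{if }g_j(Y)<X<g_{j+1}(Y),\quad j=0,\dots,N,\\
U&\mbox{if }X>g_{N+1}(Y).
\end{cases}
\]

We check \eqref{E_adm}. For $|Y|\ge Y_3$ all the graphs coincide, and the jump is the one of Step 1. For $|Y|<Y_3$ we have $-g_j'=\beta_j$, and we use Lemma \ref{L_shape}.
\begin{itemize}
\item On the graph of $g_0$ we have $\beta_0=0$, $A(v^-)=A(v_0)=0$, and $A\ge0$ on $[v^-,v_0]$.
\item On the graph of $g_j$ with $1\le j\le N$ we have $\Pi_{\beta_j}(v_{j-1})=\Pi_{\beta_j}(v_j)=\beta_j$, and $\Pi_{\beta_j}\ge\beta_j$ on $I$.
\item On the graph of $g_{N+1}$ we have \eqref{E_RH}, and $\Pi_\beta\ge\beta$ on $I$. Between $\max I$ and $w$, we have $\Pi_\beta\ge c>\beta$ for $z\ge\frac12$, while $\Pi_\beta$ is increasing in $z$ on $[z(Y),\frac12]$. So $\Pi_\beta\ge\beta$ on $[v_N,w]$.
\end{itemize}
Therefore $u^*$ is an entropy solution.

Step 3. We move the states of the weak shocks to the end states of the children. For $|Y|\le Y_4$ and $1\le j\le N$, the function $u^*$ jumps from $v_{j-1}$ to $v_j$ across $X=jh$. Let $\psi:\R\to[0,1]$ be equal to $1$ for $|Y|\le Y_6$ and to $0$ for $|Y|\ge Y_5$, with $\Lip\psi\le\lambda^{-5}$. Set
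\[
w_j^l:=v_{j-1}+\gamma\delta'\psi,\qquad w_j^r:=v_j-\gamma\delta'\psi.
\]
By Lemma \ref{L_shape}(2), on $\{|z_i|\le\delta'\}$ we have $B'=RA'$ with
\[
R=-1-\rho b_i\frac{(z^3\phi)'}{\phi'}(z_i).
\]
Since $\phi''(0)<0$, this is a smooth function with $|R|\le2$ and $|\partial_{z_i}R|\le C$.

We apply Lemma \ref{L_ext} to the line $X=jh$ with $a=h/8$, once with $(w,\bar v)=(w_j^l,v_{j-1})$ and once with $(w,\bar v)=(w_j^r,v_j)$. This is possible because the left hand side of \eqref{E_small} is at most $C\delta'\lambda^{-42}$, and $\delta'=\lambda^{800}$. In the rectangle $\{|X-jh|<h/2,\ |Y|<Y_4\}$ we replace $u^*$ with the first solution for $X<jh$ and with the second one for $X>jh$. By Lemma \ref{L_ext}(2), nothing changes near the boundary of the rectangle. The new jump is admissible, since Lemma \ref{L_shape}(2) gives
\[
A(w_j^l)=A(w_j^r)=1-\phi(\delta'\psi)=\min_{[w_j^l,w_j^r]}A.
\]

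We do this for every $j$ and call the result $\tilde u$. It is an entropy solution with values in $\hat I$, and it is the flat shock near the lateral boundary of $W$. By Lemma \ref{L_ext}(1), in the set
\[
Q_j:=\{0\le t\le 1,\ |X-jh|\le h/32,\ |Y|\le Y_7\}
\]
it equals $v^-_{I_j}$ for $X<jh$ and $v^+_{I_j}$ for $X>jh$.

Step 4. We place the new windows. For $|\bar Y|\le Y_8$ consider the window of $I_j$ with base point $x_0+jhp_k+\bar Ye_k$. By \eqref{E_vec} and \eqref{E_sigma}, its points have coordinates
\[
X=jh+\phi(\delta')s_1,\qquad Y=\bar Y-\phi(\delta')s_1+\rho(s_2+t\kappa_j),\qquad|s_1|\le2r',\ |s_2|\le r',
\]
where $s_1,s_2$ are the coefficients of $p_{k+1},q_{k+1}$. Thus $|X-jh|+|Y-\bar Y|\le\lambda'$, and the window is contained in $Q_j$. Since $X-jh$ has the sign of $s_1$, the function $\tilde u$ is the flat shock of this window.

For each $j$ we take $\lfloor(1-10\lambda)r/(\rho r')\rfloor$ values of $\bar Y$ in $[-Y_8,Y_8]$, with spacing $2(1+\lambda)\rho r'$. The resulting windows are pairwise disjoint, and their total number $P$ satisfies
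\[
(1-11\lambda)Nr\le P\rho r'\le Nr.
\]
By \eqref{E_vec} we have $|\det(p_{k+1},q_{k+1})|=\phi(\delta')\rho\,|\det(p_k,q_k)|$. Hence
\[
\frac{PD_{k+1}}{D_k}=\phi(\delta')\cdot\frac{P\rho r'}{Nr}\cdot\frac{N\ell_{k+1}}{\ell_k},
\]
and (3) follows from \eqref{E_ell}.
\end{proof}

\subsection{Passage to the limit}
\begin{proof}[Proof of Theorem \ref{T_example}]
Step 1. We define the solution for $d=2$. Let $\mathcal W_1$ consist of one window of a cell in $\I_1$, and let $u_1$ be its flat shock, extended as a planar shock to $[0,1]\times\R^2$. Assume that $u_k$ is an entropy solution which is the flat shock in each window of a finite disjoint family $\mathcal W_k$. We apply Proposition \ref{P_split} in each of these windows and we leave $u_k$ unchanged elsewhere. This gives an entropy solution $u_{k+1}$ and a family $\mathcal W_{k+1}$ with the same property.

If $W\in\mathcal W_k$ is a window of $I$, then on $W$ all the functions $u_j$ with $j\ge k$ take values in $\hat I$, an interval of length at most $3\lambda_{k-1}$. Outside the windows of $\mathcal W_k$ they coincide. Therefore $u_k$ converges in $L^\infty$ to an entropy solution $u\in C([0,1];L^1_{\rm loc}(\R^2))$, and the dissipation measures $\nu_k$ of $u_k$ converge weakly to $\nu$ in $\Omega$.

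Let $K:=\bigcap_k\bigcup_{W\in\mathcal W_k}W$, which is a compact set. By Proposition \ref{P_split}(1), each point of $K\cap\Omega$ lies in the interior of a window of every generation. Hence $K\cap\Omega\subset\mathcal R$.

Step 2. We define $\bar\nu$. Let
\[
\bar\nu_k:=\sum_{W\in\mathcal W_k}\frac{D_k}{\Leb^3(W)}\,\Leb^3\llcorner W.
\]
Since $\Leb^3(W)=8r_k^2|\det(p_k,q_k)|$ and the windows are disjoint,
\begin{equation}\label{E_dens}
\bar\nu_k\le r_k^{-1}\Leb^3.
\end{equation}
By Proposition \ref{P_split}(3), the total mass of $\bar\nu_k$ decreases to a limit $D_\infty\ge D_1\prod_{k\ge1}(1-C\lambda_k^{1/2})>0$. Let $\bar\nu$ be a weak limit point of $\bar\nu_k$. It is supported in $K$ and its time marginal is $D_\infty\Leb^1\llcorner[0,1]$. So it is a nonzero measure concentrated on $K\cap\Omega$.

The time slices of the windows in $\mathcal W_k$ have diameter at most $\theta_{k-1}$. By \eqref{E_flat}, for every $0\le\varphi\in C^1_c(\Omega)$ we get
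\[
\int\varphi\,d\nu_k\ge(1-\lambda_{k+1})\int\varphi\,d\bar\nu_k-D_1\theta_{k-1}\Lip\varphi.
\]
Letting $k\to\infty$ we obtain $\bar\nu\le\nu$, and (1) is proved.

Step 3. We estimate the measure of balls. Let $\theta_{k+1}\le r<\theta_k$ with $k\ge0$, and let $j\ge k+2$. At every fixed time, the mass that $\bar\nu_j$ gives to the slice of a window in $\mathcal W_{k+2}$ is at most the mass $D_{k+2}$ given to it by $\bar\nu_{k+2}$. These slices have diameter at most $r$. By \eqref{E_dens} and \eqref{E_theta},
\[
\bar\nu_j(B_r(y))\le\bar\nu_{k+2}(B_{2r}(y))\le Cr_{k+2}^{-1}\,r^3\le CG(r)\,r^3.
\]
Since the balls are open, the same bound holds for $\bar\nu$. Multiplying $\bar\nu$ by a small constant we get (2).

Step 4. If $d\ge3$, we extend $u$ as a function independent of $x_3,\dots,x_d$. It is an entropy solution for the flux $\tilde F$, with dissipation measure $\nu\otimes\Leb^{d-2}$. We replace $\bar\nu$ with a small multiple of $\bar\nu\otimes(\Leb^{d-2}\llcorner[0,1]^{d-2})$. For every $d\ge2$ the flux has the required nonlinearity by Proposition \ref{P_nonlinear}. Finally we set the initial datum equal to zero outside a large ball. By the finite speed of propagation \cite{Kru70}, this does not change the solution near the support of $\bar\nu$.
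\end{proof}

\begin{remark}
The example also disproves the Lagrangian form of the conjecture stated at the end of \cite{Mar22a}. In \cite[Section 5]{Mar22a} the kinetic measure $\mu$ is written as a superposition of measures $\mu_\gamma$ carried by $BV$ characteristics $\gamma=(\gamma^1,\gamma^2)$, and the conjecture is that $D_t\gamma^2$ is purely atomic for almost every $\gamma$. In that case $|\mu_\gamma|$ would be the length measure on countably many segments parallel to the $v$-axis, so it would vanish on the graph of $u|_{\mathcal R}$. By \eqref{E_graph} we would get $\nu(\mathcal R)=0$, against Theorem \ref{T_example}.
\end{remark}

\begin{remark}\label{R_type}
The second derivative of the planar flux $F$ vanishes on the Cantor set $\mathcal C$, which has positive measure by \eqref{E_ell}. A flux which is $C^\infty$ and satisfies \eqref{E_P} is of finite type \cite[Section 2.3]{Sil19} and cannot have this property. For such fluxes, for example $F(v)=(v^2,\dots,v^{d+1})$, Theorem \ref{T_singular} applies but the construction above does not.
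\end{remark}

\end{document}
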